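# The two-fluid law for weakly interacting Bose gases in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we compute the superfluid density of a three-dimensional gas of non-relativistic bosons with a weak repulsive interaction, at positive temperature. No infrared regulator is used, and the volume tends to infinity at fixed coupling. We prove that, when the coupling subsequently tends to zero, the superfluid fraction converges to $[1-(T/T_c)^{3/2}]_+$, as predicted by the two-fluid theory of London, Tisza and Landau. The normal component is obtained from a bound on the fluctuations of a squeezing operator in the purified Gibbs state. The superfluid component is obtained by reconnecting long Feynman paths and by renormalising the resulting integer flows with a summable loss.

## 1 Introduction

We consider a homogeneous gas of weakly repulsive bosons in thermal equilibrium, and we determine which fraction of it is superfluid. The particles move on the torus $\Lambda=(\mathbb R/L\mathbb Z)^3$. In units where $\hbar=2m=k_B=1$, the grand canonical Hamiltonian acts on $N$ particles as

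$$H(\theta)=\sum_{j=1}^N(-\mathrm i\nabla_j+\theta e_1)^2+\lambda\sum_{i<j}w(x_i-x_j)-\mu N .$$

The potential $w\ge0$ is even, bounded, compactly supported and bounded away from zero near the origin, and $\lambda>0$. The parameter $\theta$ describes a slow rotation of the container or, equivalently, a twist of the boundary conditions. We write $Z(\theta)=\operatorname{Tr}e^{-\beta H(\theta)}$, $H=H(0)$ and $Z=Z(0)$, and we denote by $\langle\cdot\rangle$ the Gibbs state of $H$. Its density is $\rho=\langle N\rangle/L^3$.

The **superfluid density** measures the part of the gas which does not follow the container [HF67, FBJ73, PC87]:

$$\rho_s=-\frac1{2\beta L^3}\,\partial_\theta^2\log Z(\theta)\Big|_{\theta=0}=\rho-\frac{2\beta}{L^3}\langle P_1^2\rangle. \tag{1.1}$$

Here $P$ is the total momentum. The difference $\rho_n=\rho-\rho_s$ is the **normal density**.

London [Lon38] and Tisza [Tis38] proposed to identify the superfluid with the condensate. Landau [Lan41] identified the normal fluid with the gas of elementary excitations, and obtained

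$$\rho_n=2\beta\int k_1^2\,n_k(1+n_k)\frac{d^3k}{(2\pi)^3},$$

where $n_k$ is their Bose distribution. At fixed temperature and weak coupling the dispersion relation is $k^2$ to leading order. Both pictures then predict $\rho_n=\min\{\rho,\rho_c\}$, where $\rho_c=\zeta(3/2)(4\pi\beta)^{-3/2}$. For the ideal gas this is an explicit computation [FBJ73].

With an interaction, Lieb, Seiringer and Yngvason [LSY02] proved complete superfluidity of the ground state in the Gross-Pitaevskii limit, where the size of the system is comparable to the healing length. The variational upper bounds of Leggett [Leg70], see also [PTR98], reduce to $\rho_s\le\rho$ for a homogeneous gas. The free energy of dilute gases is known to first order in the interaction [Sei08, Yin10, BBCD25]. However, a phase twist changes the total free energy only by an amount of order $L$, which such expansions do not resolve.

In infinite volume, Galanda and Pinamonti [GP26] construct equilibrium states by a loop vertex expansion. Its convergence requires an infrared regulator, which is removed together with the coupling and, in the Gross-Pitaevskii regime, at vanishing temperature. More recently, Bose-Einstein condensation in the thermodynamic limit has been proved for dilute gases at sufficiently low temperature [OAI26a, OAI26b, OAI26c]. These results do not determine $\rho_s$. To our knowledge, the two-fluid law has not been derived for an interacting continuum gas in the thermodynamic limit.

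### 1.1 Strategy and results

Our main result is the following.

**Theorem 1.1.** *Fix $w$, $\beta>0$ and $\rho>0$. For every $\lambda$ and $L$, let $\mu$ be the chemical potential for which $\langle N\rangle=\rho L^3$. Then*

$$\lim_{\lambda\to0}\ \sup_{L\ge\lambda^{-2}}\big|\rho_s-[\rho-\rho_c]_+\big|=0 .$$

*Equivalently, $\rho_s/\rho$ converges uniformly in the volume to $[1-(T/T_c)^{3/2}]_+$, where $T=1/\beta$ and $T_c=4\pi(\rho/\zeta(3/2))^{2/3}$.*

In particular, for $T<T_c$ and every sufficiently small fixed $\lambda$, both components have strictly positive density in the thermodynamic limit. We do not treat the dilute limit with a fixed potential or the Gross-Pitaevskii scaling. We also do not prove that $\rho_s$ converges as $L\to\infty$ at fixed $\lambda$: the theorem controls all its limit points.

Local convergence to the ideal gas does not imply the theorem, because $\langle P_1^2\rangle$ contains correlations at all distances. The two bounds control these correlations by different methods.

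#### 1.1.1 The normal component

The lower bound on $\rho_n$ is Theorem 4.1 in the main text. We apply the uncertainty principle, in the purified Gibbs state, to $P_1$ and to an extensive squeezing operator $\mathsf T$. The difficulty is to bound the variance of $\mathsf T$ without knowing that correlations decay.

This operator changes sign under a shift of the imaginary time by $\beta/2$, so its variance is controlled by its time derivative, which is of order $\lambda$. The derivative is an anti-selfadjoint operator, and it is also represented by a real random variable. The two second moments have opposite signs and differ only by local terms. Hence both are of order $\lambda^2L^3$.

The argument extends the mechanism behind the diamagnetic inequality [Sim76]. Antiperiodicity in imaginary time was used by Hastings [Has04] to prove clustering for lattice fermions, together with propagation bounds which we do not need.

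#### 1.1.2 The superfluid component

The lower bound on $\rho_s$ is Theorem 6.1 in the main text. By [PC87], $\rho_s$ is proportional to the variance of the total displacement of the Feynman paths. We cut the long paths into pieces much shorter than the healing length and distribute them into families of bounded local size. After a suitable conditioning the families are independent, and each of them is a random integer flow with rare defects.

The use of joint bounds on defective cells, of replacements of Brownian bridges, and of groups of movable paths goes back to the work on condensation [OAI26a, OAI26b, OAI26c]. There, random lattice routes are used to bound the one-particle density matrix. Since we need the exact constant, we renormalise the flows instead (Theorem 5.1). Integer flows were studied with correlation inequalities and duality by Fröhlich and Spencer [FS82], but our weights are not of ferromagnetic type. We remove the rounding errors at each scale with auxiliary random variables, in the spirit of Edwards and Sokal [ES88].

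### 1.2 Content of the paper

Section 2 recalls the loop representation. Section 3 contains the density estimates and identifies the local limit of the state. The normal component is analysed in Section 4. Section 5, which is purely probabilistic, treats the renormalisation of integer flows. It is applied to the gas in Section 6, where Theorem 1.1 is proved. Some facts about Brownian bridges are collected in Appendix A.

## 2 Framework

After rescaling lengths we may assume $\beta=1$. Limits, and the symbol $o(1)$, refer to a sequence with $\lambda\to0$ and $L\ge\lambda^{-2}$. We pass to subsequences freely. The constants $c,C$ never depend on $\lambda$ or $L$. We write $\Omega=Z^{-1/2}e^{-H/2}$ and $\hat w_0=\int w$.

### 2.1 Loop representation

Let $p_t$ be the kernel of $e^{t\Delta}$ and let $W^t_{xy}$ be the Brownian bridge measure, of total mass $p_t(x-y)$. Increments and diameters of paths refer to their lifts to $\mathbb R^3$. The bridges used below have duration $O(\lambda^{-1})\ll L^2$, so periodic images are negligible. On $\mathbb R^3$ we put $\gamma_0=\sum_{n\ge1}p_n$, so that $\gamma_0(0)=\rho_c$.

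By the Feynman-Kac formula [Gin71], the Gibbs state is described by a random finite family $\eta$ of loops of integer length, with law

$$\mathbb P(d\eta)=\frac1Z\sum_{k\ge0}\frac1{k!}\nu^{\otimes k}(d\eta)\,e^{-V(\eta)},\qquad \nu=\sum_{n\ge1}\frac{e^{\mu n}}n\int dx\,W^n_{xx}.$$

Time is read modulo one. A loop of length $n$ thus consists of $n$ **strands** $x_i(t)$, and

$$V(\eta)=\lambda\int_0^1\sum_{i<j}w(x_i(t)-x_j(t))\,dt .$$

We write $V(\omega,\omega')$ for the mutual energy of two families of paths. Since $w$ is superstable, all finite volume expressions below are finite. The law $\mathbb P$ is invariant under translations of space and time.

Let $\mathcal D$ be the sum of the increments of all strands in the direction $e_1$. Then $Z(\theta)=Z\,\mathbb E e^{\mathrm i\theta\mathcal D}$, and therefore

$$\rho_s=\frac{\mathbb E\mathcal D^2}{2L^3}. \tag{2.1}$$

Given the loops of length larger than $n$, the other loops form a Poisson process reweighted by the decreasing function $e^{-V}$. By the Harris inequality [LP17], they are **dominated** by the Poisson process with the corresponding restriction of $\nu$ as intensity.

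If $\mu\le-c<0$, this applies to all loops. Then $\rho<\rho_c$ for large $L$. Moreover, only loops which wind around the torus contribute to $\mathcal D$, so

$$\mathbb E\mathcal D^2\le\int \mathcal D^2d\nu+\Big(\int|\mathcal D|\,d\nu\Big)^2\le Ce^{-c'L}. \tag{2.2}$$

### 2.2 Deletion of segments

A **segment** is a portion of a loop, strictly shorter than the loop. Segments are **disjoint** if they have no point of the loops in common.

Fix starting times $s_i$ and durations $t_i$. Let $\zeta$ denote what remains of $\eta$ after the deletion of disjoint segments $\omega_1,\dots,\omega_k$. The Markov property gives

$$\mathbb E\sum_{\omega_1,\dots,\omega_k}F(\omega,\zeta)\,e^{V(\eta)-V(\zeta)}=\int dx\,dy\int \mathsf M_{xy}(d\zeta)\int\prod_ie^{\mu t_i}W^{t_i}_{x_iy_i}(d\omega_i)\,F(\omega,\zeta). \tag{2.3}$$

Here $\mathsf M_{xy}$ is the positive measure on configurations with open paths which represents the imaginary time correlation of the annihilation operators $\psi(x_i)$ at times $s_i$ and of the creation operators $\psi^*(y_i)$ at times $s_i+t_i$ [Gin71]. Operators at equal times are normal ordered.

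When all times are integers, the mass of $\mathsf M_{xy}$ is the kernel of the reduced density matrix $\gamma^{(k)}$. We write $\gamma=\gamma^{(1)}$. Unless stated otherwise, segments start and end at integer times.

### 2.3 Scales and sparse sets

Let $\xi=\lambda^{-1/2}$ be the **healing length** and let $\tau=2\lceil b_0\xi^2\rceil$. Loops of length larger than $\tau$ are **long**, and the others are **short**.

We use dyadic partitions of $\Lambda$. The **blocks** $Q$ have side between $b_1\sqrt\tau$ and $2b_1\sqrt\tau$, and $Q^+$ is the union of $Q$ and the adjacent blocks. The constants $b_0,b_1\ge1$ are fixed in Lemma 6.4. The **small cubes** $u$ have side of order one, so small that $w(x-y)\ge8c_1>0$ for $x,y\in u$.

We write $N(f)=\sum_if(x_i(0))$, and $\bar N(f)$ for the average of $\sum_if(x_i(t))$ over time. For $f=1_U$ we write $N_U$ and $\bar N_U$. Finally,

$$\mathcal E(U)=\int_0^1\sum_{u\subset U}N_u(t)^2dt,\qquad h_Q(x)=e^{-\operatorname{dist}(x,Q)/\xi}.$$

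A random subset $B$ of a lattice torus is **$\varepsilon$-sparse** if $\mathbb P(S\subset B)\le\varepsilon^{|S|}$ for every deterministic $S$. We shall repeatedly use the following rule:

> If $k$ random sets satisfy this inequality for all $r$-separated $S$, then the $r$-neighbourhood of their union is $C\varepsilon^{1/C}$-sparse, with $C=C(k,r)$.

To see this, pass to a $(3r+1)$-separated subset of $S$. Sum over the choices of a nearby point and of one of the $k$ sets for each of its elements, and retain the set which is chosen most often.

## 3 Density estimates and the local limit

### 3.1 Exponential moments

**Lemma 3.1.** *Assume $\mu\le C\lambda$. There is $s_0>0$ such that, for every small cube $u_0$, every $0\le f\le\lambda+s_01_{u_0}$ and every union of blocks $U$,*

$$\mathbb Ee^{N(f)}\le e^{C\int f},\qquad \mathbb Ee^{c_1\lambda\mathcal E(U)}\le e^{C\lambda|U|}.$$

By stationarity and Jensen's inequality, the first bound also holds for $\bar N(f)$. In particular, the particle number in a region of bounded size has bounded moments of all orders.

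*Proof.* Let $\mathbb E'$ be the expectation in the measure reweighted by

$$\exp\Big(N(f)+2sc_1\lambda\int_0^1\sum_{u\subset U}N_u(t)(N_u(t)-1)\,dt\Big),\qquad 0\le s\le1 .$$

We show that, uniformly in $f,s,U$, the density at time zero is bounded and $\mathbb E'\mathcal E(Q)\le C\xi^3$. The lemma then follows by integrating the logarithmic derivative with respect to the strength of the reweighting, and by using $N^2\le2N(N-1)+1$.

The second term in the exponent lowers the pair potential, which remains at least $\lambda w/2$. Let $V'$ and $H'$ be the new energy and Hamiltonian. The state at time zero is proportional to $e^{N(f)/2}e^{-H'}e^{N(f)/2}$, so its one-particle density matrix $\gamma'$ is a positive operator. With $\mathcal N=\max_Q\mathbb E'N_Q$, we get

$$\langle h_Q,\gamma'h_Q\rangle\le C\xi^3\mathcal N.$$

Every path now carries a factor $e^{f(\omega)}$, where $f(\omega)$ is the sum of $f$ over its positions at integer times. This factor is controlled by Lemma A.2. Since $\sum n^{-3/2}<\infty$, Poisson domination shows that the short loops have bounded density, and that their contribution to $N_u(t)$ has a bounded second moment.

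For the long loops we use (2.3) with one segment of duration $\tau$. If $F\ge0$ satisfies $\int W^\tau_{xy}e^{f(\omega)}F\le a\,\xi^{-3}h_Q(x)h_Q(y)$, then

$$\mathbb E'\sum_\omega F(\omega)\,e^{V'(\eta)-V'(\zeta)}\le Ca\,\mathcal N. \tag{3.1}$$

We make three choices of $F$.

First, let $F$ indicate that $\omega$ meets $Q^+$, so that $a=C$. Every strand of a long loop belongs to $\tau$ segments, and two strands in the same small cube interact with strength at least $4c_1\lambda$. Using $e^x\ge x$ and $\lambda\tau\ge1$, and adding the short loops, we obtain

$$\mathbb E'\mathcal E(Q^+)\le C(\mathcal N+\xi^3).$$

Next, let $F$ indicate that $\omega$ starts in $Q$ and leaves $Q^+$ before time one. Now $a=o(1)$, hence

$$\mathbb E'N_Q\le\mathbb E'\bar N_{Q^+}+C\xi^3+o(\mathcal N)\le C\xi^{3/2}(\mathcal N+\xi^3)^{1/2}+o(\mathcal N).$$

Maximising over $Q$ gives $\mathcal N\le C\xi^3$.

Finally, take $F=g(\omega(\tau/2))$ with $g\ge0$ supported in $Q$. Then $a=C\xi^{-3}\int g$, and (3.1) bounds the density. ∎

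### 3.2 The local limit

Let $\mathcal W$ be the space of functions on $\mathbb R^3$ whose $L^2$ norms over the unit cubes are summable. We periodise these functions when we use them on $\Lambda$. Put

$$m_c=\hat w_0\rho_c+\int w\gamma_0 .$$

**Lemma 3.2.** *Assume $\mu\to0$ and $\mu\le C\lambda$. Along a subsequence there are constants $\varrho_1\ge0$ and $\varrho_2\ge\varrho_1^2$ with the following properties.*

1. *When tested on $\mathcal W$, $\gamma$ converges to $\gamma_0+\varrho_1$, and $\gamma^{(2)}(x_1,x_2;y_1,y_2)$ converges to*
$$\varrho_2+\sum_{\pi\in S_2}\Big(\prod_{i=1,2}\big(\gamma_0(x_i-y_{\pi i})+\varrho_1\big)-\varrho_1^2\Big).$$
2. *If $f,g\in\mathcal W$ and $\int f=0$, then $\operatorname{Tr}\,\Omega a^*(f)\Omega a(g)\to\langle g,(2\sinh(-\Delta/2))^{-1}f\rangle$.*
3. *The density converges to $\rho_c+\varrho_1$, and $\gamma(x)\le\varrho_1+o(1)$ uniformly for $|x|\ge\xi^{1/2}$.*
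4. *If $\mu/\lambda\to m$, then $\varrho_1=[m-m_c]_+/\hat w_0$ and $\varrho_2=\varrho_1^2$.*

*Proof.* By Lemma 3.1, expectations of monomials in $a(f)$ and $a^*(f)$ are bounded by products of $\mathcal W$ norms. They therefore converge along a subsequence. Duhamel's formula reads

$$e^{-tH}a^*(f)=a^*(e^{t\Delta}f)e^{-tH}-\int_0^te^{-(t-s)H}R_se^{-sH}ds,\qquad R_s=[V-\mu N,a^*(e^{s\Delta}f)],$$

and Lemma 3.1 gives $\langle R_s^*R_s+R_sR_s^*\rangle=o(1)$. In an eigenbasis of $H$, the Cauchy-Schwarz inequality gives

$$Z^{-1}\big|\operatorname{Tr}e^{-(1-t)H}Ae^{-tH}B\big|\le\langle A^*A+AA^*\rangle^{1/2}\langle B^*B+BB^*\rangle^{1/2}. \tag{3.2}$$

Taking $t=1$ in Duhamel's formula, we find that the limit satisfies $\langle a^*(f)A\rangle=\langle A\,a^*(e^\Delta f)\rangle$ for every polynomial $A$.

It follows that the limit of $\gamma$, minus $\gamma_0$, is invariant under $e^\Delta$ in each variable. Since $e^{n\Delta}f\to0$ in $\mathcal W$ when $\int f=0$, this difference is a constant $\varrho_1$. The same argument applies to the limit of $\gamma^{(2)}$, minus the sum over $\pi$ in (1). The inequalities for $\varrho_1$ and $\varrho_2$ follow by testing on large cubes. This proves (1), and the choice $t=1/2$ gives (2).

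For (3), we drop the interaction of the first $J$ periods of the open path which represents $\gamma$. This gives

$$\gamma(x)\le(1+o(1))\Big(\sum_{n\le J}p_n(x)+(p_J*\gamma)(x)\Big)$$

for fixed $J$. The last term is largest at $x=0$, where it converges to $\varrho_1+\sum_{n>J}p_n(0)$. This proves both upper bounds. The lower bound on the density follows from $\gamma(0)\ge(p_t*\gamma)(0)$ as $t\to0$.

For (4), put $\varrho=[m-m_c]_+/\hat w_0$. As a trial state we take the Gibbs state of $d\Gamma(-\Delta+\lambda^2)$, displaced by the constant $\sqrt\varrho$. The displacement changes neither the entropy nor the kinetic energy. Applying the Gibbs variational principle to $H$ and to this free Hamiltonian, we get

$$\langle V-\mu N\rangle\le\langle V-\mu N\rangle_{\rm trial}+\lambda^2\langle N\rangle .$$

By (1) and Fatou's lemma for traces,

$$\liminf\frac{\langle V\rangle}{\lambda L^3}\ge e_0+m_c\varrho_1+\tfrac12\hat w_0\varrho_2,\qquad e_0=\tfrac12\hat w_0\rho_c^2+\tfrac12\int w\gamma_0^2 .$$

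In the trial state the limit is given by the same expression, with $\varrho_1=\varrho$ and $\varrho_2=\varrho^2$. Using (3), we conclude that $\varrho_2-2\varrho\varrho_1+\varrho^2\le0$. Since $\varrho_2\ge\varrho_1^2$, the claim follows. ∎

The density increases with $\mu$. Hence, for the prescribed density of Theorem 1.1, Lemma 3.2 shows that $\mu\le C\lambda$. If $\rho_0:=\rho-\rho_c>0$, it also shows that

$$\mu/\lambda\to m_c+\hat w_0\rho_0,\qquad \varrho_1=\rho_0,\qquad\varrho_2=\rho_0^2. \tag{3.3}$$

## 4 The normal component

**Theorem 4.1.** *If $\mu\to0$ and $\mu\le C\lambda$, then $\liminf\,2\langle P_1^2\rangle/L^3\ge\rho_c$.*

We work in the space of Hilbert-Schmidt operators, where $\Omega$ is a unit vector. The symbol $A\otimes B$ denotes the map $X\mapsto AXB$, whose adjoint is $A^*\otimes B^*$.

Take real $\varphi,\chi\in C_c^\infty(\mathbb R^3)$, with $\varphi$ odd and $\chi$ even, and let $\varphi_z,\chi_z$ be their translates. Put $G=\varphi*\chi$ and $\hat G=-\mathrm ig$, so that $g$ is real and odd. The **squeezing operator** is

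$$\mathsf T=\int_\Lambda\big(a^*(\varphi_z)\otimes a(\chi_z)-a(\chi_z)\otimes a^*(\varphi_z)\big)dz=-\mathrm i\sum_kg_k\big(a_k^*\otimes a_k-a_k\otimes a_k^*\big).$$

It is symmetric, and it changes sign when the two factors are exchanged. Writing $\mathsf T=\sum A\otimes B$, we define

$$\dot{\mathsf T}=\sum\big([H,A]\otimes B+A\otimes[H,B]\big).$$

Taking adjoints shows that $\dot{\mathsf T}$ is antisymmetric. Moreover, the one-body part of $H$ cancels between the two terms, so that $\dot{\mathsf T}$ is proportional to $\lambda$.

For two expressions $U=\sum A\otimes B$ and $U'=\sum A'\otimes B'$, and for $0\le t\le\frac12$, put

$$\langle U(t)U'\rangle=\frac1Z\sum\operatorname{Tr}\Big(e^{-(\frac12-t)H}Ae^{-tH}A'e^{-(\frac12-t)H}Be^{-tH}B'\Big).$$

*Proof of Theorem 4.1.* We first show that

$$\|\mathsf T\Omega\|^2=\sum_kg_k^2+O(\lambda)L^3. \tag{4.1}$$

Let $f(t)=\langle\mathsf T(t)\mathsf T\rangle$. Then $f'(t)=\langle\dot{\mathsf T}(t)\mathsf T\rangle$, and

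$$f(0)=\sum\operatorname{Tr}\,\Omega AA'\Omega BB',\qquad f(\tfrac12)=\sum\operatorname{Tr}\,\Omega A'B\Omega B'A,\qquad\|\mathsf T\Omega\|^2=\sum\operatorname{Tr}\,\Omega AA'\Omega B'B .$$

Exchanging $A$ with $B$ in the second sum shows that $f(\frac12)=-f(0)$. The commutators $[B,B']$ are numbers, and they give

$$f(0)=\|\mathsf T\Omega\|^2-\sum_kg_k^2.$$

Lemma 4.2 below represents $\mathsf T$ and $\dot{\mathsf T}$ by real stationary processes $X_t$ and $\dot X_t$. Since $\dot{\mathsf T}$ is antisymmetric, $\langle\Omega,\dot{\mathsf T}^2\Omega\rangle\le0$. The lemma therefore gives

$$\mathbb E\dot X_t^2\le C\lambda^2L^3,\qquad\mathbb EX_t^2\le\|\mathsf T\Omega\|^2+CL^3 .$$

By the same lemma and the Cauchy-Schwarz inequality,

$$|f'(t)|\le C\lambda L^{3/2}\big(\|\mathsf T\Omega\|+L^{3/2}\big).$$

Since $2f(0)=-\int_0^{1/2}f'$, this proves (4.1).

Next, $P_1$ commutes with $\Omega$ and $[P_1,a_k^*]=k_1a_k^*$. By cyclicity of the trace,

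$$\langle P_1\Omega,\mathsf T\Omega\rangle=-\mathrm i\sum_kg_kk_1\operatorname{Tr}\,\Omega a_k^*\Omega a_k .$$

By translation invariance, the last sum is $\pm L^3\operatorname{Tr}\,\Omega a^*(\varphi)\Omega a(\partial_1\chi)$. Lemma 3.2(2) and (4.1) now yield

$$\liminf\frac{\langle P_1^2\rangle}{L^3}\ge\frac1{(2\pi)^3\int g^2}\Big(\int\frac{g(k)\,k_1}{2\sinh(k^2/2)}\,d^3k\Big)^2 .$$

The admissible $g$ are dense among the real odd functions in $L^2$. With $n_k=(e^{k^2}-1)^{-1}$, the supremum of the right hand side is thus

$$\int k_1^2\,n_k(1+n_k)\frac{d^3k}{(2\pi)^3}=\frac{\rho_c}2,$$

where the last equality is an integration by parts. ∎

The representation used in this proof is established in the next lemma.

**Lemma 4.2.** *For $U\in\{\mathsf T,\lambda^{-1}\dot{\mathsf T}\}$ there are real stationary processes $X^U_t$, functions of $\eta$, such that for $0<t<\frac12$*

$$\big|\langle U(t)U'\rangle-\mathbb EX_t^UX_0^{U'}\big|\le CL^3,\qquad\big|\langle\Omega,U^2\Omega\rangle-\mathbb E(X^U_0)^2\big|\le CL^3 .$$

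*Proof.* The first term of $\mathsf T(t)$ annihilates a particle at $x$ at time $t$ and creates one at $y$ at time $t+\frac12$, with weight $G(y-x)$. The second term is the same insertion, shifted by $\frac12$ in time and with the opposite sign. For $\lambda^{-1}\dot{\mathsf T}$ the weight is multiplied by

$$\Xi=(w*n)(y,t+\tfrac12)-(w*n)(x,t),$$

where $n$ is the empirical measure of the remaining particles. For $\mathsf T$ we put $\Xi=1$.

Fix $R$ so large that $\tilde p(y-x):=W^{1/2}_{xy}(\operatorname{diam}\le R)$ is bounded below on the support of $G$. Define $X^U_t=Y_t-Y_{t+1/2}$, where

$$Y_t=\sum_\omega\frac{G(y-x)}{\tilde p(y-x)}\;\Xi\;e^{V(\eta)-V(\eta\setminus\omega)-\mu/2}.$$

The sum runs over the segments from time $t$ to time $t+\frac12$ of diameter at most $R$, and $x,y$ are their endpoints.

Write $G(y-x)=\int\varphi_z(y)\chi_z(x)\,dz$. This decomposes both the operators and the random variables into local terms, indexed by $z$. Consider two such terms, at $z$ and $z'$.

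If $|z-z'|\ge C$, the corresponding operators commute at equal times. The two segments are disjoint and do not interact, and neither affects the factor $\Xi$ of the other. By (2.3), the two sides of each claimed inequality receive exactly the same contribution.

If $|z-z'|<C$, we bound the two contributions separately. The local term of $Y_t$ is bounded by a product of local particle numbers and of $e^{C\lambda\bar N_{U_z}}$, where $U_z$ is a region of bounded size. Its moments are bounded by Lemma 3.1. For $0<t<\frac12$, formula (2.3) expresses the operator term as the expectation of a sum over pairs of disjoint segments, whose weights obey the same bound. The local terms of $\langle\Omega,U^2\Omega\rangle$ are bounded by (3.2) and Lemma 3.1.

The pairs with $|z-z'|<C$ have total measure $CL^3$, and the lemma follows. ∎

## 5 Renormalisation of integer flows

Let $\mathbb T=(\mathbb Z/2^j\mathbb Z)^3$. Let $\mathcal Z\subset\mathbb Z^3$ be a finite set containing $0$ and $e_1$, with weights $\kappa_z>0$. Both the set and the weights are assumed to be invariant under the symmetries of the cube. For an array $n=(n_{q,z})_{q\in\mathbb T,z\in\mathcal Z}$ and for $M>0$ we put

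$$\Theta=\sum_z\kappa_zz_1^2,\qquad\mathcal J(n)=\sum_{q,z}z_1n_{q,z},\qquad n^-_q=\min_z\frac{n_{q,z}}{M\kappa_z}.$$

**Theorem 5.1.** *Fix $\mathcal Z$, $\kappa$ and $\varepsilon,c_*\in(0,\frac1{10})$. Let $M$ be sufficiently large, and then let $j$ be sufficiently large. Consider a random array $n$ of nonnegative integers, a $\sigma$-algebra $\mathcal G$ and a $\mathcal G$-measurable set $B\subset\mathbb T$. Assume the following.*

1. *The sums $\sum_zn_{q,z}$ and $\sum_zn_{q-z,z}$, and the entries with $q\in B$, are $\mathcal G$-measurable. Given $\mathcal G$, the law of $n$ is proportional to $\prod\kappa_z^{n_{q,z}}/n_{q,z}!$ on the set of all arrays with these data.*
2. *The set $B\cup\{q:n_q^-<c_*\}$ is $e^{-\sqrt M}$-sparse.*
3. *For every $q$, $\mathbb P(n_q^-<1-\varepsilon)\le\varepsilon c_*$.*

*Then, with an absolute constant $C$,*

$$\mathbb E\operatorname{Var}(\mathcal J(n)\mid\mathcal G)\ge(1-C\varepsilon)M\Theta|\mathbb T| .$$

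To **reveal** a random variable means to add it to the conditioning $\sigma$-algebra. We may enlarge the probability space and reveal variables freely, since this can only decrease the expected conditional variance.

### 5.1 Systems of flows

We use two graphs. The first is the nearest neighbour graph of a torus. The second is the bipartite graph with an edge $(q,z)$ from $(q,\mathrm{out})$ to $(q+z,\mathrm{in})$. In both cases an edge has a base point $q$ and a displacement $z$, so that $\mathcal J$ is defined. A **flow** is a real function on the edges. The sums in hypothesis (1) prescribe the divergence of $n$ on the bipartite graph.

Let $\alpha>0$ be a small absolute constant, fixed in Section 5.2, and put $\vartheta=\alpha/6$. A **system of scale $\sigma$** consists of a random integer flow $m$, a $\sigma$-algebra $\mathcal G$, and $\mathcal G$-measurable $B$, $F$, $(r_e)$ with the following properties, where $R=\sigma^{1+\vartheta}$.

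- **(S1)** The $m_e$ are independent, with law proportional to $\exp(-k^2/2\sigma^{2+\vartheta})$ on the integers $|k|\le R$.
- **(S2)** The divergence of $m$, and its values on the edges based in $B$, are $\mathcal G$-measurable. These edges and their base points are called **frozen**. Given $\mathcal G$, the law of $m$ is proportional to $e^F$ on the integer flows with these data and with $\|m\|_\infty\le R$.
- **(S3)** $F$ is a $C^2$ function on the real flows. It is a sum of terms, each of which depends only on the edges based within distance 3 of one site. Furthermore, $0\le-F''\le\operatorname{diag}(r_e)$ and $\sigma^{-2-\vartheta}\le r_e\le\sigma^{-2}$.
- **(S4)** $B$ is $\sigma^{-\alpha}$-sparse.

The **initial system** is constructed from $n$ as follows. Put $\sigma_0^2=c_*M\min_z\kappa_z/3$. Sample $m$ on the bipartite graph as in (S1), independently of everything else, and reveal $n^0=n-m$. Freeze the sites of $B$, and the sites where $n^0_{q,z}<c_*M\kappa_z/2$ for some $z$, by revealing $m$ there. Since $R\ll M$, hypothesis (2) shows that the frozen set is $e^{-\sqrt M}$-sparse.

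On every other edge, the conditional weight of $m_e$ is the weight in (S1) times $\kappa_z^k/k!$ at $k=n^0_e+m_e$. We interpolate this weight with the Gamma function and continue its logarithm quadratically outside $[-R,R]$. Since $(\log\Gamma)''(x+1)\le1/x$, we obtain a system of scale $\sigma_0$ with

$$r_e=(n_e^0-R)^{-1}+\sigma_0^{-2-\vartheta},$$

where the first term is omitted on frozen edges. By hypothesis (3), for large $M$,

$$r_q^*:=\Theta^{-1}\max_z\kappa_zr_{q,z}\le\sigma_0^{-2},\qquad\mathbb Er_q^*\le\frac{1+C\varepsilon}{M\Theta}. \tag{5.1}$$

We put $\bar r=\max_q\mathbb Er_q^*$ for the initial system, and $\bar r=\max_e\mathbb Er_e$ for a nearest neighbour system.

**Proposition 5.2.** *Consider the initial system, or a nearest neighbour system, of sufficiently large scale $\sigma$. Let $b$ be the power of two in $(\sigma^\vartheta/2,\sigma^\vartheta]$, and assume that the side of the torus is at least $100b$. Then there is a nearest neighbour system on the torus of cubes of side $b$, with $\mathcal G'\supset\mathcal G$ and*

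$$\sigma'^2=\frac{b\sigma^2}{1+b^{-1/4}},\qquad b\,\bar r'\le\bar r+b^{-1/4}\sigma^{-2},$$

*such that $\mathcal J(m)-b\mathcal J(m')$ is $\mathcal G'$-measurable.*

*Proof of Theorem 5.1.* We apply Proposition 5.2 as long as possible, and at least once. Let $b_i$ be the successive values of $b$ and let $\mathsf b=\prod_ib_i$. They grow at least geometrically, so $\sum_ib_i^{-1/4}\to0$ as $M\to\infty$. By (5.1), the last system satisfies

$$\mathsf b\,\bar r\le\frac{1+C\varepsilon}{M\Theta}.$$

Let $\sigma$ be its scale. Its torus has side $\mathsf l<100\sigma^\vartheta$. With probability tending to one as $M\to\infty$, it has no frozen site and $\|m\|_\infty\le R/2$.

Let $\mathbf 1$ be the flow equal to one on the edges parallel to $e_1$ and to zero elsewhere. It has no divergence, and $\mathcal J(\mathbf 1)=\mathsf l^3$. We reveal the line $m+\mathbb Z\mathbf 1$. When there are no frozen sites, the conditional log-weight along this line is concave, with second derivative at least $-s^{-2}$, where

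$$s^{-2}=\sum_{e\parallel e_1}r_e .$$

By (S3), we have $1\ll s\ll R$. Lemma 5.3 below thus bounds the conditional variance of $\mathcal J(m)$ from below by $(1-\varepsilon)\mathsf l^6s^2$, on an event of probability at least $1-\varepsilon$. By the Cauchy-Schwarz inequality, its expectation is at least $(1-\varepsilon)^3\mathsf l^3/\bar r$.

Since $\mathcal J(n)-\mathsf b\mathcal J(m)$ has been revealed, we conclude that

$$\mathbb E\operatorname{Var}(\mathcal J(n)\mid\mathcal G)\ge(1-\varepsilon)^3\,\frac{\mathsf b^2\mathsf l^3}{\bar r}=(1-\varepsilon)^3\,\frac{|\mathbb T|}{\mathsf b\,\bar r}.\qquad∎$$

**Lemma 5.3.** *For every $\varepsilon>0$ there is $K_0$ with the following property. Let a law on an interval of integers be proportional to $e^F$, where $0\le-F''\le s^{-2}$ and $s\ge K_0$. Assume that, with probability at least $1/2$, the distance to both ends of the interval is at least $K_0s$. Then the variance is at least $(1-\varepsilon)s^2$.*

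*Proof.* Take a sequence of counterexamples with $K_0\to\infty$. Centre each of them and rescale it by $s$. By Chebyshev's inequality, both ends of the interval tend to infinity. The rescaled log-weights have bounded second derivatives, and their slopes at the origin are bounded because the laws are tight.

A subsequence therefore converges to a density $e^{-U}$ on $\mathbb R$ with $0\le U''\le1$ and with variance at most $1-\varepsilon$. Its Fisher information is $\int U''e^{-U}\le1$. This contradicts the Cramér-Rao inequality. ∎

### 5.2 Proof of Proposition 5.2

We denote the coarse sites by $X$, the coarse edges by $E=(X,i)$, and we put $X'=X+e_i$. We take $R'=\sigma'^{1+\vartheta}\le bR$.

**Interpolation.** Let $\Phi_E$ be the nearest neighbour flow on $X\cup X'$ which is parallel to $e_i$ and has divergence $b^{-3}(1_X-1_{X'})$. For a coarse flow $v$, put $\Phi v=\sum v_E\Phi_E$. This is the lattice version of the Raviart-Thomas interpolation [RT77]. On each edge,

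$$(\Phi v)_e=b^{-2}\sum_Ec_{eE}v_E,\qquad c_{eE}\ge0,\quad\sum_Ec_{eE}=1,\quad\sum_ec_{eE}=b^3. \tag{5.2}$$

**Routing.** We now construct a linear map $T$ from nearest neighbour flows to flows on the graph of the system. It has bounded range and bounded coefficients, avoids the frozen edges, and satisfies

$$\operatorname{div}Tf=\iota_*\operatorname{div}f$$

for a map $\iota$ which moves the sites by a bounded distance. The map $T$ is needed only near the **usable** coarse sites, defined in each of the two cases below. An edge $E$ is usable if its base point is usable.

*Nearest neighbour system.* Put $K=\lceil1/\alpha\rceil$. Call $X$ usable if at most $K$ frozen sites lie in the cubes within distance 3 of $X$. Call a site $x$ clear if $\{x+ke_1:|k|\le K\}$ misses $B$. Let $\iota(x)$ be the first clear site among $x+ke_2$, $0\le k\le K$. It exists because each frozen site obstructs at most one of these candidates.

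If $x$ and $y$ are neighbours, the clear segments through $\iota(x)$ and $\iota(y)$ cross at least $K+1$ common planes orthogonal to $e_1$. One of these planes contains no nearby frozen site. Hence $\iota(x)$ and $\iota(y)$ are joined by a path of length at most $CK$ which avoids $B$. The map $T$ sends the edge $xy$ to this path, and leaves it unchanged if both ends are clear.

Only a bounded number of edges per cube is changed. Therefore $\|T\Phi v-\Phi v\|_2^2\le Cb^{-4}\|v\|_2^2$ for $v$ supported on usable edges.

*Initial system.* Call $X$ usable if there is no frozen site in the cubes within distance 3, and put $\iota(q)=(q,\mathrm{in})$. To the edge $(q,i)$ we first assign the flow with values $\kappa_zz_i/\Theta$ on the edges $(q,z)$.

By symmetry, its divergence differs from the required one by a function on the in-vertices with vanishing sum and vanishing first moments. We remove this difference with a fixed, finitely supported nearest neighbour flow, in which the edge $(x,k)$ is realised by $+1$ on $(x,e_k)$ and $-1$ on $(x,0)$. The total of this correction in each direction is zero.

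For $f=\Phi v$, the correction is thus bounded by the local oscillation of $f$. This oscillation is of order $b^{-3}|v|$ inside the cubes, and of order $b^{-2}|v|$ near their faces. Hence the correction has squared norm at most $Cb^{-2}\|v\|_2^2$. The main part satisfies

$$\sum_zr_{q,z}\big(\kappa_z\,z\cdot f(q)/\Theta\big)^2\le r_q^*\,|f(q)|^2 .$$

In the next formula, $r_e$ stands for $r_q^*$ when $e=(q,i)$ and the system is the initial one. In both cases, (5.2) and convexity give

$$-F''[T\Phi v,T\Phi v]\le\sum_Ev_E^2\Big((1+b^{-1/2})\,b^{-4}\sum_ec_{eE}r_e+Cb^{-3/2}\sigma^{-2}\Big). \tag{5.3}$$

Let $r'_E$ be the bracket in (5.3) plus $\sigma'^{-2-\vartheta}$. For large $b$,

$$b\,r'_E\le b^{-3}\sum_ec_{eE}r_e+b^{-1/4}\sigma^{-2}.$$

This gives both $r_E'\le\sigma'^{-2}$ and the asserted bound on $\bar r'$.

**Rounding.** Let $y_X$ be a flow inside $X$ which carries a unit mass from its centre to the uniform distribution. For usable $E$,

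$$\varphi_E=T(y_X+\Phi_E-y_{X'})$$

is a unit flow between the images under $\iota$ of the two centres. By the integrality of network flows, for every integer $k$ there is an integer flow $\Psi_E(k)$ with the same divergence as $k\varphi_E$, and such that

$$\Delta_E(k)=\Psi_E(k)-k\varphi_E$$

has all entries of modulus less than one.

The flow $\Delta_E(k)$ has no divergence. It is supported on a $\mathcal G$-measurable graph of unfrozen edges, of size $O(b^3)$ and diameter $O(b)$. Fix a spanning forest of this graph. Then $\Delta_E(k)$ is a combination, with coefficients of modulus less than one, of $O(b^3)$ fundamental cycles of length $O(b^3)$. We call them the **cycles of $E$**. None of them winds around the torus.

**The coarse flow.** Sample $m'$ as in (S1) at scale $\sigma'$, independently of everything else. Write $\Psi(v)=\sum\Psi_E(v_E)$, the sum being over usable edges. Reveal $m^0=m-\Psi(m')$, and reveal $m'$ on the unusable edges. This also reveals $\operatorname{div}m'$. Since $\mathcal J(\Psi(m'))-b\mathcal J(m')$ depends only on revealed data, $\mathcal J(m)-b\mathcal J(m')$ is revealed as well.

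Let $\mathcal A$ be the set of integer coarse flows $v$ with $\|v\|_\infty\le R'$ which have the revealed divergence and the revealed values. For $v\in\mathcal A$ the terms containing $y_X$ add up to a revealed flow. Hence

$$m^0+\Psi(v)=y(v)+\sum_E\Delta_E(v_E),\qquad y(v)=y^0+T\Phi v,$$

with $y^0$ revealed and with $v$ restricted to the usable edges. The conditional weight of $v\in\mathcal A$ is

$$\exp\Big(F'(v)+\sum_EG_E(v)\Big)\;1\big(\|m^0+\Psi(v)\|_\infty\le R\big),\qquad F'(v)=F(y(v))-\frac{\|v\|_2^2}{2\sigma'^{2+\vartheta}}. \tag{5.4}$$

Here we add the flows $\Delta_E$ to $y(v)$ one at a time, in a fixed order, and $G_E$ is the increment of $F$ when $\Delta_E$ is added. By (5.3), $F'$ satisfies (S3). Each $G_E$ depends only on the coarse edges within distance 10 of $E$.

**Removal of the rounding errors.** Call $X$ **regular** if two conditions hold for every $v\in\mathcal A$. The constraint in (5.4) must hold on the edges based in $X$, and $|G_E(v)|\le\sigma^{-1/2}$ for the usable edges $E$ at $X$. Regularity depends only on revealed data.

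Accept the regular sites independently, with probabilities

$$\exp\Big(-\sum_{E\text{ at }X}\big(G_E(m')+\sigma^{-1/2}\big)\Big),$$

and reveal the outcomes. Let $B'$ consist of the unusable sites, together with all sites within distance 10 of an irregular or rejected site. Reveal $m'$ on the edges based in $B'$.

At an accepted site, the acceptance probability cancels the factors $e^{G_E}$ in (5.4). At every other site, all the extra factors now depend only on frozen variables. The conditional weight is therefore $e^{F'}$, and (S2) holds.

**Sparseness of $B'$.** All the intermediate flows above differ from $m$ by at most $CR'b^{-2}+C\le R/4$ on each edge. By the locality of $F$ and by (S3),

$$|G_E(v)|\le Cb^3\max_{\mathfrak c}|\langle\nabla F(m),\mathfrak c\rangle|+Cb^3R\sigma^{-2},$$

where $\mathfrak c$ runs over the cycles of $E$. Note that $Cb^7R\sigma^{-2}\le\sigma^{-1/2}$. Thus an irregular site either lies near an edge with $|m_e|>R/2$, or has a **steep** cycle, meaning that $|\langle\nabla F(m),\mathfrak c\rangle|>b^4R\sigma^{-2}$.

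For well separated coarse sites, we have the following bounds per site on the joint probabilities.

- An edge with $|m_e|>R/2$ nearby costs $Cb^3e^{-\sigma^\vartheta/8}$, by (S1).
- A steep cycle, with no such edge nearby, costs $Cb^3e^{-\sigma^{2\vartheta}}$. Indeed, adding $\pm\lfloor R/4\rfloor\mathfrak c$ to $m$ respects the constraints in (S2) and increases $F$ by at least $R^2\sigma^{-2}$. This can be done simultaneously at all the sites, with at most $Cb^3$ preimages per site.
- A rejection costs $6\sigma^{-1/2}$.
- An unusable site costs $(Cb^3\sigma^{-\alpha})^K\le C\sigma^{-1/2}$ by (S4). For the initial system it costs $Cb^3e^{-\sqrt M}$.

By the rule of Section 2.3, $B'$ is $C\sigma^{-1/C_0}$-sparse, where $C_0\geq 10$ is an absolute constant which does not depend on $\alpha$. We choose $\alpha=1/(2C_0)$. Since $\sigma'\le\sigma^{1+\vartheta}$, property (S4) holds for large $\sigma$. ∎

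## 6 The superfluid component

**Theorem 6.1.** *In the setting of Theorem 1.1, assume $\rho_0=\rho-\rho_c>0$. Then $\liminf\rho_s\ge\rho_0$.*

*Proof of Theorem 1.1.* We pass to a subsequence on which either $\mu\le-c<0$ or $\mu\to0$. In the first case $\rho<\rho_c$, and $\rho_s\to0$ by (2.1) and (2.2). In the second case $\rho\ge\rho_c$ by Lemma 3.2, and Theorem 4.1 with (1.1) gives $\limsup\rho_s\le\rho-\rho_c$. The matching lower bound is Theorem 6.1 if $\rho>\rho_c$, and it follows from (2.1) if $\rho=\rho_c$. ∎

### 6.1 Links

Given $\varepsilon>0$, we shall choose three constants in this order: $A$ large, $M$ large and $\delta$ small. After that we let $\lambda\to0$. In this section the constants $c,C$ may depend on $A$. Any dependence on $M$ or $\delta$ is indicated.

Divide $\Lambda$ into dyadic **cells** $q\in\mathbb T$ of side $\ell\in[\delta\xi,2\delta\xi)$. Put $p=1/(A\ell^2)$ and $\mathcal Z=\mathbb Z^3\cap[-A,A]^3$.

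A **link** is a path of integer duration $n\in[\sqrt A\,\ell^2,A^2\ell^2]$ and of diameter at most $A^2\ell$. It has **type** $(q,z)$ if it starts in the cell $q$ and ends in the cell $q+z$, with $z\in\mathcal Z$. Let $k(x,y)$ be the total mass of the measure

$$\sum_np(1-p)^{n-1}e^{\mu n}\,W^n_{xy}(d\omega)\,1(\omega\text{ is a link}),$$

and let $\Pi_{xy}$ be its normalisation. Define

$$\kappa_z=\Big(1-\frac1A\Big)\min_{|y-z|_\infty\le1}\int_{\sqrt A}^{A^2}\frac{e^{-t/A}}A\,W^t_{0y}(\operatorname{diam}\le A^2)\,dt .$$

By Brownian scaling, $\ell^3k(x,y)\ge\kappa_z$ for $x\in q$, $y\in q+z$ and small $\lambda$. Scaling by $\sqrt A$ and Fatou's lemma give $\liminf_{A\to\infty}\Theta/A\ge\int_0^\infty2te^{-t}dt=2$. We fix $A$ such that

$$\Theta\ge2A(1-\varepsilon). \tag{6.1}$$

We now **mark** each particle at time zero independently, with probability $p$. Suppose that the path from a mark to the next mark on the same loop is a link of type $(q,z)$ from $x$ to $y$. We **accept** it with probability $\kappa_z/(\ell^3k(x,y))$. The two marks are allowed to coincide.

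Given $\eta$, a segment $\omega$ which is a link of duration $n$ is accepted with total probability

$$\mathsf p(\omega)=p^2(1-p)^{n-1}\frac{\kappa_z}{\ell^3k(x,y)} .$$

Let $Y_{q,z}(\eta)$ be the sum of $\mathsf p(\omega)$ over the segments of type $(q,z)$. Its nominal value is

$$\bar Y_z=\rho_0\,p\,\ell^3\kappa_z=\rho_0\ell\kappa_z/A,$$

which diverges as $\lambda\to0$. The following two lemmata are proved in Section 6.3.

**Lemma 6.2.** *There is $c_2>0$, independent of $\delta$, such that the set of cells $q$ with $Y_{q,z}<c_2\bar Y_z$ for some $z$ is $o(1)$-sparse.*

**Lemma 6.3.** *For every $z\in\mathcal Z$, $\limsup\mathbb E(Y_{q,z}/\bar Y_z-1)^2\le C\delta^2$.*

### 6.2 Proof of Theorem 6.1

Assign the accepted links independently and uniformly to

$$\mathsf F=\lfloor\rho_0\ell/(AM)\rfloor$$

**families**. Let $n^f_{q,z}$ be the number of links of type $(q,z)$ in the family $f$.

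**Reconnection.** Let $\zeta$ be the marked configuration without the accepted links. Reveal $\zeta$, and reveal the sets of starting points and of end points of each family.

A pair $(x,y)$ is **admissible** if $x$ is a starting point and $y$ is an end point of the same family, and if their cells differ by some $z\in\mathcal Z$. By the Markov property, the accepted links form an admissible matching $\pi$ with conditional weight

$$e^{-(V(\eta)-V(\zeta))}\prod_x\kappa_{z(x,\pi x)}\,\Pi_{x,\pi x}(d\omega_x). \tag{6.2}$$

The acceptance probability has replaced the kernel $k$ by a function of the cells alone.

For every admissible pair which is not used by $\pi$, sample an independent **virtual link** from $\Pi_{xy}$. Each admissible pair now carries one link, actual or virtual. We then declare **conflicts** independently, as follows.

- A virtual link $\omega$ has a conflict of its own with probability $1-e^{-V(\omega)-V(\omega,\zeta)}$.
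- Two links with different starting points and different end points, not both actual, are in conflict with probability $1-e^{-V(\omega,\omega')}$.

In view of (6.2), the joint law can also be described in another way. All links and all conflicts are sampled according to these rules, with no distinction between actual and virtual links. The result is then weighted by $\prod\kappa_{z(x,\pi x)}$ and by the indicator that no conflict occurs among the links used by $\pi$.

Reveal all links and all conflicts, but not $\pi$. Let $B^f$ be the set of cells in which some link of the family $f$ with a conflict starts. Reveal $\pi x$ for all starting points $x$ of that family in these cells, and call the resulting $\sigma$-algebra $\mathcal G$.

No conflict restricts the rest of the matching. The families are therefore independent given $\mathcal G$. The number of matchings with prescribed type counts is proportional to $1/\prod n_{q,z}!$. Hence each $n^f$, with the set $B^f$, satisfies hypothesis (1) of Theorem 5.1.

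The increment of a link of type $(q,z)$ is $\ell z$, plus a function of its end point, minus a function of its starting point. Thus $\mathcal D-\ell\sum_f\mathcal J(n^f)$ is $\mathcal G$-measurable, and by symmetry among the families

$$\mathbb E\mathcal D^2\ge\ell^2\,\mathsf F\;\mathbb E\operatorname{Var}(\mathcal J(n^1)\mid\mathcal G). \tag{6.3}$$

It remains to verify hypotheses (2) and (3), with $c_*=\min\{c_2/4,1/20\}$.

**Good cells.** Let $U_q$ be the union of the cells within distance $20A^2$ of $q$, and let $Q$ be the block which contains $q$. Call $q$ **good** if

$$\min_z\frac{Y_{q,z}}{\bar Y_z}\ge c_2,\qquad\bar N_{U_q}\le C\ell^3,\qquad\mathcal E(Q^+)\le C\xi^3 .$$

Since $\lambda\ell^3\to\infty$, Lemmata 3.1 and 6.2 show that the other cells form an $o(1)$-sparse set if $C$ is large.

We now condition on $\eta$. The counts and the conflicts at $q$ depend only on auxiliary variables attached to $U_q$. They are therefore independent for cells at distance larger than $100A^2$.

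**Counts.** Consider the number of accepted segments of type $(q,z)$. Its conditional mean is $Y_{q,z}$. Its conditional variance is at most $4Y_{q,z}$, because overlapping segments exclude each other and positive correlations arise only from common end points. As $\bar Y_z\to\infty$, this number is concentrated around its mean.

The assignment to the families is binomial. By Chernoff's bound, at a good cell we have $n^-_q\ge c_*$, except with conditional probability $Ce^{-cM}+o(1)$.

Similarly, Lemma 6.3 gives

$$\mathbb P(n_q^-<1-\varepsilon)\le Ce^{-c\varepsilon^2M}+C\delta^2\varepsilon^{-2}+o(1).$$

This proves hypothesis (3) for large $M$ and small $\delta$.

**Conflicts.** Let $q$ be good. Every link lasts at least $\ell^2$, so at most $C\ell$ accepted links lie in $U_q$. Moreover, $\mathsf F\ge c\ell/M$. The laws $\Pi_{xy}$ are mixtures of bridges conditioned on events of probability at least $c$. By Lemma A.1, virtual links $\omega,\omega'$ near $q$ thus satisfy

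$$\mathbb E\big(V(\omega)+V(\omega,\eta)\big)\le C\lambda\ell^2+C\lambda\ell^{1/2}\xi^{3/2}\le C\delta^{1/2},\qquad\mathbb EV(\omega,\omega')\le C\lambda\ell .$$

A link of the first family which starts in $q$ can have a conflict in three ways. We bound the expected number of conflicts of each kind by averaging over the assignment to the families.

1. The link is virtual, and the conflict is of its own or with an actual link. The first family has at most $CM^2$ virtual links near $q$ on average. The contribution is at most $CM^2\delta^{1/2}$.
2. Both links are virtual. There are at most $C(M)\ell$ such pairs on average. The contribution is at most $C(M)\lambda\ell^2\le C(M)\delta^2$.
3. The link is actual, and the other link is virtual. The virtual link is determined by two further accepted links of a common family. For a given triple of accepted links, the required assignment has probability $\mathsf F^{-2}$. The sum over the actual link is bounded by the interaction with $\eta$. The contribution is at most $\mathsf F^{-2}(C\ell)^2\,C\delta^{1/2}\le CM^2\delta^{1/2}$.

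Consequently, a good cell belongs to $B^1\cup\{n^-<c_*\}$ with conditional probability at most

$$Ce^{-cM}+C(M)\delta^{1/2}+o(1).$$

By conditional independence and the rule of Section 2.3, hypothesis (2) holds if we take $M$ large, then $\delta$ small, and then $\lambda$ small.

**Conclusion.** Theorem 5.1, together with (6.3) and (6.1), gives

$$\mathbb E\mathcal D^2\ge(1-C\varepsilon)\,\ell^2\,\mathsf F M\,\Theta\,(L/\ell)^3\ge(1-C\varepsilon)\,2\rho_0L^3,$$

where the constant in front of $\varepsilon$ is absolute. Since $\varepsilon$ is arbitrary, the theorem follows from (2.1). ∎

### 6.3 Technical lemmata on long loops

We first show that the interaction prevents a shortage of long loops at the scale of the healing length. A segment of duration $\tau$ is called **tame** if its diameter is at most $r\xi$.

**Lemma 6.4.** *The constants $b_0,b_1,r$ can be chosen, depending only on $w$ and $\rho_0$, so that the blocks met by fewer than $\xi^3/2$ tame segments form an $o(1)$-sparse set.*

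*Proof.* Let $\bar N_Q^{\rm l}$ be the contribution of the long loops to $\bar N_Q$. We first prove that $\{Q:\bar N^{\rm l}_Q\le\xi^3\}$ is $o(1)$-sparse. To do so, we insert one loop in each block of a given set $S$.

The inserted loop consists of $J=\lceil\log^2\xi\rceil$ bridges of duration $\tau$. They join independent uniform points of the central cube of side $\sqrt\tau$, and they are conditioned to stay in the middle half of $Q$. The measure $\nu$ dominates $(J\tau)^{-1}c^Je^{\mu J\tau}$ times this law, with $c$ an absolute constant. For large $b_1$, the conditioning event has probability as close to one as we wish.

We apply the Harris inequality to the short loops, and then Jensen's inequality. The mean energy per bridge consists of the following terms.

- The Poisson process of short loops has density $\rho_c+o(1)$. It contributes $\lambda\tau(\hat w_0\rho_c+o(1))$.
- By Lemma A.1, the self-interaction is at most $\lambda\tau(\int w\gamma_0+\hat w_0\rho_0/2)$ for large $b_1$.
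- The other bridges of the loop contribute at most $CJ\lambda\sqrt\tau=o(1)$.
- At every time, the position of a bridge has density at most $C\tau^{-3/2}$. If $\bar N_Q^{\rm l}\le\xi^3$, the long loops thus contribute at most $C$, uniformly in $b_0$.

By (3.3), the total weight per bridge is at least $c\exp(\lambda\tau\hat w_0\rho_0/4)$. This exceeds $e$ if $b_0$ is large.

After the insertion, each block of $S$ contains at most $\xi$ loops of length $J\tau$. The Mecke formula [LP17] therefore gives

$$\mathbb P\big(\bar N^{\rm l}_Q\le\xi^3\text{ for all }Q\in S\big)\le(\xi J\tau e^{-J})^{|S|},$$

and the base tends to zero.

Now let $t_Q(\omega)$ be the fraction of time which a segment of duration $\tau$ spends in $Q$. Then $\sum_\omega t_Q(\omega)=\bar N_Q^{\rm l}$. It remains to show that the blocks for which the segments that are not tame contribute more than $\xi^3/2$ to this sum form an $o(1)$-sparse set.

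Suppose that this happens for all $Q\in S$, and put $n=\lfloor c\xi\rfloor|S|$ with $c$ small. Give a segment which is not tame the weight $\sum_{Q\in S}t_Q\le1$. Every segment has points in common with at most $2\tau+1$ segments. Hence the ordered $n$-tuples of disjoint segments have total weight at least $(\xi^3|S|/4)^n$.

On the other hand, Gaussian bounds give

$$\int W^\tau_{xy}\;t_Q\,1(\text{not tame})\le\epsilon(r)\,\xi^{-3}h_Q(x)h_Q(y),$$

where $\epsilon(r)\to0$ as $r\to\infty$. The Cauchy-Schwarz inequality gives

$$\Big\|\prod_ia(h_{Q_i})\Omega\Big\|^2\le(C\xi^3)^n\,\mathbb E\prod_iN(h_{Q_i}).$$

By (2.3), the expected total weight is thus at most $(C\epsilon(r))^n\,\mathbb EN(h)^n$, where $h=\sum_{Q\in S}h_Q\le C$. Lemma 3.1, applied to $f=nh/(\xi^3|S|)$, gives $\mathbb EN(h)^n\le(C\xi^3|S|)^n$.

The probability in question is therefore at most $(C\epsilon(r))^n$. This is at most $2^{-n}$ for large $r$, as required. ∎

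*Proof of Lemma 6.2.* Since $\delta$ is fixed, it suffices to prove that the blocks which contain a deficient cell form an $o(1)$-sparse set. We take $r\xi$ larger than the side of a block.

By Lemmata 3.1 and 6.4, we may restrict our attention to blocks which are met by at least $\xi^3/2$ tame segments, and whose neighbourhood $U$ of radius $20r\xi$ satisfies $\mathcal E(U)\le C\xi^3$. Fix a well separated set $S$ of blocks, and a type $(q,z)$ in each of them. Let $E$ be the event that every block of $S$ has these two properties and that $Y_{q,z}<c_2\bar Y_z$ for its type.

Fix an integer $k$. On $E$, each block offers at least $(c\xi^3)^k$ ordered choices of $k$ disjoint tame segments. We replace each chosen segment, running from $x$ to $y$, by a path $\omega'$ with the weight

$$\frac{W^\tau_{xy}(d\omega')}{p_\tau(x-y)}\;Y_{q,z}(\omega').$$

Here $Y_{q,z}(\omega')$ is the sum of $\mathsf p$ over the links of type $(q,z)$ contained in $\omega'$. We retain only the links which start at a time in $[\tau/3,\tau/2]$, and only the paths which stay within distance $10r\xi$ of $q$. The total mass of what remains is at least

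$$c\,\tau^{3/2}\cdot\tau\cdot\tau^{-3}\,\bar Y_z=c\,\tau^{-1/2}\bar Y_z .$$

After normalisation, $\omega'$ is a mixture of concatenations of three bridges. Each of them has duration at most $\tau$ and is conditioned on an event of probability at least $c$. By Lemma A.1, the mean energy of the new paths is at most

$$Ck(\lambda\tau+\lambda\tau^{1/4}\xi^{3/2})+Ck^2\lambda\sqrt\tau\le Ck$$

per block, for small $\lambda$. The energy of the old segments is nonnegative and can be dropped. None of these constants depends on $\delta$.

The replacement increases $Y_{q,z}$ by at most $k(p\tau+1)=o(\bar Y_z)$. In the new configuration every link lies in at most $\tau$ segments of duration $\tau$. The sum of $Y_{q,z}(\omega')$ over all these segments is therefore at most $2c_2\tau\bar Y_z$.

Exchanging the old and the new paths preserves the non-interacting reference measure. By Jensen's inequality we obtain

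$$\mathbb P(E)\prod_{Q\in S}\big(c\,\xi^3\tau^{-1/2}\bar Y_z\big)^k\le\prod_{Q\in S}\big(2c_2\tau\bar Y_z\big)^k .$$

Since $\tau^{3/2}\le C\xi^3$, this gives $\mathbb P(E)\le2^{-k|S|}$ for small $c_2$. There are at most $(C\delta^{-3})^{|S|}$ choices of the types, and $k$ is arbitrary. The lemma follows. ∎

*Proof of Lemma 6.3.* Let $\mathfrak m_n$ be the intensity measure of the segments of duration $n$, with $n$ in the range allowed for links. By (2.3),

$$\mathfrak m_n\le e^{\mu n}\gamma(x-y)\,dx\,dy\,W^n_{xy}.$$

We compare it with $\mathfrak m^0_n=\rho_0e^{\mu n}\,dx\,dy\,W^n_{xy}$. By Lemma 3.2(3) and $\gamma\le\rho$, the positive part of $\mathfrak m_n-\mathfrak m_n^0$ has mass $o(1)$ per unit volume.

The mass of $\mathfrak m_n$ per unit volume is the density of the loops longer than $n$. By Poisson domination, it is at least $\rho_0-o(1)$. The mass of $\mathfrak m_n^0$ per unit volume is at most $\rho_0(1+C\delta^2)$. Hence the two measures differ in total variation by at most $C\delta^2+o(1)$ per unit volume.

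Replacing $\mathfrak m_n$ by $\mathfrak m_n^0$ in $\mathbb EY_{q,z}$ gives exactly $\bar Y_z$. Therefore

$$\mathbb EY_{q,z}\ge\bar Y_z\,(1-C\delta^2-o(1)).$$

In the second moment, the pairs of segments with a point in common contribute at most $C\,\mathbb EY_{q,z}$. For the disjoint pairs we use (2.3), the Cauchy-Schwarz inequality and translation invariance. This gives

$$\mathbb EY_{q,z}^2\le C\,\mathbb EY_{q,z}+\big(p\kappa_z\ell^{-3}\big)^2\,\|a(1_q)^2\Omega\|^2 .$$

The kernel of $\gamma^{(2)}$ is pointwise nonnegative, so we may replace $q$ by a covering with $(1+o(1))(\ell/R)^3$ disjoint cubes $U$ of fixed side $R$. For two of these cubes, (3.3) and Lemma 3.2(1) give

$$\|a(1_U)a(1_{U'})\Omega\|^2\le\big\langle(a^*(1_U)a(1_U))^2\big\rangle\to R^{12}\big(\rho_0^2+O(R^{-1})\big),$$

because $\gamma_0(x)=O(|x|^{-1})$. Using the triangle inequality and letting $R\to\infty$, we get

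$$\|a(1_q)^2\Omega\|^2\le\ell^{12}(\rho_0^2+o(1)).$$

Thus $\mathbb EY_{q,z}^2\le\bar Y_z^2(1+o(1))$, and the lemma follows. ∎

## A Brownian bridges

**Lemma A.1.** *Let $\omega,\omega'$ be independent normalised bridges with arbitrary endpoints, starting at integer times, with integer durations at most $t\le\tau$. Let $\eta$ be a fixed configuration. Then*

$$\mathbb EV(\omega)\le C\lambda t,\qquad\mathbb EV(\omega,\omega')\le C\lambda\sqrt t,\qquad\mathbb E\big[V(\omega,\eta);\,\omega\subset U\big]\le C\lambda t^{1/4}\mathcal E(\tilde U)^{1/2},$$

*where $\tilde U$ is a neighbourhood of $U$ of bounded width. If $\omega$ has duration $\tau$ and displacement $O(\sqrt\tau)$, then*

$$\mathbb EV(\omega)\le\lambda\tau\Big(\int w\gamma_0+o(1)\Big).$$

*Proof.* For a bridge of duration $t$, an increment over the lag $j$ has density at most $C(j(1-j/t))^{-3/2}$. The first bound follows from

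$$\sum_{0<j<t}(t-j)\,(j(1-j/t))^{-3/2}\le Ct .$$

The terms with $j>J$ contribute at most $Ct/\sqrt J+C\sqrt t$. For fixed $j$ and displacement $O(\sqrt t)$, the density of the increment converges to $p_j$ in $L^1$. This proves the last assertion.

For two independent bridges, $\mathbb Ew(\omega(s)-\omega'(s'))\le C(1+d+d')^{-3/2}$. Here $d$ and $d'$ are the distances of $s$ and $s'$ from the ends of the respective time intervals. Summing over $s'-s\in\mathbb Z$ and integrating over $s$ gives the second bound.

Applied to two copies of $\omega$, the same computation shows that the mean occupation numbers of the small cubes have $L^2$ norm at most $Ct^{1/4}$ over one period. The third bound follows by the Cauchy-Schwarz inequality. ∎

**Lemma A.2.** *Let $f$ and $f(\omega)$ be as in Lemma 3.1 and its proof. If $s_0$ is small, then for $1\le t\le\tau$*

$$\int W^t_{xy}(d\omega)\,e^{2f(\omega)}\le Ct^{-3/2}e^{-c|x-y|^2/t}.$$

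*Proof.* The part of $f$ bounded by $\lambda$ contributes at most a constant factor. By transience, the expected number of visits of a Brownian path to $u_0$ at integer times up to $\tau$ is bounded, uniformly in the starting point. By the Markov property, this number has a bounded exponential moment of some order, which we call $8s_0$.

Each half of the bridge measure is dominated by $Ct^{-3/2}$ times the Wiener measure. The Cauchy-Schwarz inequality therefore gives $\int W^t_{xy}e^{4f(\omega)}\le Ct^{-3/2}$. A second application of the same inequality, against the mass $p_t(x-y)$, gives the claim. ∎
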